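\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\tilde{\mathbb E}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\sos}{\le_{\mathrm{sos}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\polylog}{polylog}

\title{Resilience is Certifiable in Gaussian Space:\\ List Decoding Beyond Linear Models}
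\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Algorithms for data that consists mostly of outliers need the inliers to be resilient, and they also need a sum-of-squares (SoS) proof of that fact. Such proofs have been constructed one at a time. We show that for Gaussian data they exist in great generality. Consider any inequality, built from tensor contractions, between bounded tensors and the low-degree moments of a subset of Gaussian space. If it holds in every dimension, then up to an arbitrarily small error it has an SoS proof on a sample of polynomial size, and the degree of the proof does not depend on the dimension. In particular, resilience implies certifiable resilience, and the Carbery--Wright inequality has an SoS proof. For every constant inlier fraction $\alpha$ this gives the first polynomial time algorithms for list decodable polynomial regression, and for list decodable subspace recovery when the inliers are an arbitrary well conditioned polynomial image of a Gaussian. The lists have length $O(1/\alpha)$ and the error is independent of the dimension. The univariate certificates used in earlier work provably do not exist for cubic polynomials.
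\end{abstract}

\tableofcontents

\section{Introduction}

In the harshest model of data contamination, only an $\alpha$ fraction of the points come from the model being fitted, and an adversary supplies the rest. For $\alpha\le 1/2$ the adversary can plant several equally convincing models, so no single estimate can be trusted. List decodable learning \cite{BBV08,CSV17} asks instead for $O(1/\alpha)$ estimates, one of which is accurate.

A short list exists when the clean data is \emph{resilient} \cite{SCV18}, meaning that no sizeable subset of it fits a wrong parameter. Finding the list efficiently has required more. Raghavendra and Yau \cite{RY20}, building on \cite{KKK19,RY19}, showed that it suffices for resilience to have a low-degree sum-of-squares proof. They call this \emph{certifiable resilience}, and they established it for Gaussian subspace recovery. Their framework leaves a basic question open: when does the statistical property come with a certificate?

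The main obstacle is anti-concentration. For linear functions of a Gaussian it is certified by approximating the indicator of an interval with a univariate polynomial. For nonlinear functions the inequality is still true, by a theorem of Carbery and Wright \cite{CW01}, but that route to a certificate is closed (Section~\ref{sec:hard}). To our knowledge no polynomial time algorithm was known even for fitting a cubic polynomial to high dimensional Gaussian covariates when one tenth of the points are inliers.

\paragraph{Results.}
We show that in Gaussian space the certificate comes for free. A \emph{contraction polynomial} is a fixed linear combination of products of tensors in which each index is summed against an index of another factor, such as $\sum_{ijk}T_{ijk}M_{ij}v_k$. One such formula makes sense in every dimension $d$.

\begin{theorem}[Informal version of Theorem~\ref{thm:transfer}]\label{thm:informal}
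Let $F$ be a contraction polynomial in a tuple of tensors $\theta$ and the low-degree Hermite moments of a function $w:\R^d\to[0,1]$. Suppose that $F\ge0$ for all $d$, all $w$ and all $\theta$ in a ball. For every $\eps>0$ there is a $D$, independent of $d$, with the following property. If the moments are computed on $N\ge d^D$ Gaussian samples with weights $w_1,\dots,w_N$, then with high probability $F\ge-\eps$ has a degree $D$ SoS proof from the ball constraint and $w_i^2=w_i$.
\end{theorem}

It follows that every resilient Gaussian model is certifiably resilient, and hence list decodable in polynomial time (Theorem~\ref{thm:resilience}). It also follows that the Carbery--Wright inequality has an SoS proof of dimension-free degree (Corollary~\ref{cor:cw}).

For the algorithms we use the corruption model of \cite{RY20}. Clean points $X_1,\dots,X_N$ are generated from independent $x_1,\dots,x_N\sim N(0,I_d)$, where $d\ge2$. The adversary inspects them, keeps a set $S$ of $\alpha N$ of them, and replaces the rest arbitrarily. The algorithm sees the resulting points $\tilde X_1,\dots,\tilde X_N$. In the next two theorems $C$ is an absolute constant.

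\begin{theorem}[Subspace recovery]\label{thm:subspace}
For all $\alpha\in(0,1]$, $\ell\ge1$ and $\kappa\ge1$ there is a $D$ such that the following holds. Let $G:\R^d\to\R^d$ be an unknown polynomial map of degree at most $\ell$, and let $P$ be a rank $k$ projection with $P\preceq\E\,G(x)G(x)^T\preceq\kappa P$. Let $X_i=G(x_i)+\gamma_i$, where $\sum_i\norm{\gamma_i}^2\le\sigma^2N$ and $N\ge d^D$. Given the corrupted data and $k,\sigma,\eps$, an algorithm running in time $N^{O(D)}\polylog(1/\eps)$ outputs $O(1/\alpha)$ rank $k$ projections $\Pi_j$ such that, with probability at least $0.9$,
\[
\min_j\norm{\Pi_j-P}_F\le\eps+\Big(\frac{C\ell\kappa}{\alpha^2}\Big)^{\ell}\frac{\sigma}{\alpha}.
\]
\end{theorem}

The setting of \cite{RY20} is $G(x)=Px$. The new range is $\ell\ge2$, where the inliers may lie on a curved manifold and, for $\ell\ge3$, may have tails heavier than exponential. Polynomial features of such data are again a polynomial image of a Gaussian. So on noiseless data with well conditioned features, the theorem also recovers the polynomial equations of the manifold.

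\begin{theorem}[Polynomial regression]\label{thm:regression}
For all $\alpha\in(0,1]$ and $\ell\ge1$ there is a $D$ such that the following holds. Let $p^*$ be a polynomial of degree at most $\ell$ on $\R^d$ with $\E\,p^*(x)^2\le\rho^2$. Let $X_i=(x_i,p^*(x_i)+\gamma_i)$, where $\sum_i\gamma_i^2\le\sigma^2N$ and $N\ge d^D$. Given the corrupted data and $\rho,\sigma,\eps$, an algorithm running in time $N^{O(D)}\polylog(\rho/\eps)$ outputs $O(1/\alpha)$ polynomials $p_j$ such that, with probability at least $0.9$,
\[
\min_j\big(\E\,(p_j(x)-p^*(x))^2\big)^{1/2}\le\eps+\Big(\frac{C\ell}{\alpha^2}\Big)^{\ell}\frac{\sigma}{\alpha}.
\]
\end{theorem}

We prove that $D$ is independent of $d$ but do not estimate it, and the value that the proof yields is very large. Some dependence on $\alpha$ is expected, because statistical query algorithms need $d^{\mathrm{poly}(1/\alpha)}$ resources already for linear regression \cite{DKPPS21}.

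\paragraph{Techniques.}
A random projection to a constant dimension $m$ nearly preserves every contraction. In dimension $m$ a classical Positivstellensatz supplies a certificate, and one would like to average it over the projection. This fails as it stands. The projected tensors have heavy tails, and the degree of the certificate is too high for the tails to be ignored. We therefore average over one row of the projection at a time. Each row enters linearly, so it contributes only light tails, and these can be cut off with a polynomial. This gives a dimension-free Positivstellensatz (Section~\ref{sec:psatz}).

A second step concerns the weights (Section~\ref{sec:sample}). We construct a contraction polynomial that is positive on moments that are far from those of every function $w:\R^d\to[0,1]$, and that SoS can prove to be nonpositive on the sample.

\subsection{Related Work}

\paragraph{Subspace recovery and regression.}
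Hardt and Moitra \cite{HM13} study subspace recovery under general position assumptions. List decodable linear regression was introduced in \cite{KKK19,RY19}, and list decodable subspace recovery in \cite{RY20,BK21}. Bakshi and Kothari \cite{BK21} obtain Frobenius error $O(1/\alpha)$ when quadratic forms of the inliers are certifiably hypercontractive, and arbitrarily small error under certifiable anti-concentration. Under certifiable anti-concentration and hypercontractivity, Ivkov and Kothari \cite{IK22} estimate covariances and reach exponentially small error in polynomial time. For Gaussian inliers these works have explicit exponents, which we do not improve.

\paragraph{Certifiable concentration and anti-concentration.}
Upper bounds on moments are certifiable for low-degree polynomials \cite{BBHKSZ12}, under a Poincar\'e inequality \cite{KSS18}, for subgaussian distributions \cite{DHPT25} and for log-concave distributions \cite{Sto26}. Anti-concentration is a lower bound, and less is known about it. The certificates of \cite{KKK19,RY19} cover linear functions of spherically symmetric distributions with light tails. Those of \cite{BKRTV24} have logarithmic degree and cover linear functions of certain light-tailed distributions, including product distributions. Kane \cite{Kan11} showed that bounded independence fools polynomial threshold functions of Gaussians. That result treats one polynomial at a time, while a certificate must treat the coefficients as indeterminates.

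\paragraph{Dimension-free positivity.}
Particular inequalities of Boolean and Gaussian analysis were given SoS proofs in \cite{BBHKSZ12,OZ13,DMN13}. The closest analogue of Theorem~\ref{thm:psatz} that we know is the weak Positivstellensatz for graph densities of Lov\'asz and Szegedy \cite{LS12}, where the variables are bounded entrywise. Contractions are the partition functions of edge colouring models, whose positivity and limits are studied in \cite{Sze07,RS16}. Our random projection is a variant of the dimension reduction of Ghazi, Kamath and Raghavendra \cite{GKR18}. Replacing a ball constraint by a high-degree perturbation is an idea of Lasserre and Netzer \cite{LN07}.

\section{List Decoding via SoS}

\subsection{Sum-of-Squares Proofs}

We write $f\sos g$ if $g-f$ is a sum of squares of polynomials. For a system $\cA=\{g_j\ge0,\ h_i=0\}$ we write $\cA\vdash_D f\ge0$ if
\[
f=S_0+\sum_jS_jg_j+\sum_ic_ih_i,
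\]
where the $S_j$ are sums of squares and every term has degree at most $D$. Proofs can be added, multiplied by sums of squares and chained, and polynomials can be substituted for their variables. We use three standard facts without comment.
\begin{itemize}
\item Sums of squares of bounded degree form a closed convex cone, so they can be averaged.
\item A nonnegative quadratic form is a sum of squares.
\item A univariate polynomial that is nonnegative on $[0,\infty)$ has the form $S_0(r)+rS_1(r)$. Its value at a sum of squares is therefore a sum of squares.
\end{itemize}

A degree $D$ \emph{pseudoexpectation} for $\cA$ is a linear functional $\pE$ with $\pE\,1=1$ and $\pE f\ge0$ whenever $\cA\vdash_Df\ge0$. One can optimize over pseudoexpectations by a semidefinite program of size $n^{O(D)}$, where $n$ counts variables and constraints. As is customary, we suppress numerical precision.

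\subsection{Contractions}

Let $\theta=(\theta_1,\theta_2,\dots)$ be a finite tuple of tensors over $\R^d$ whose orders are fixed. Order zero is allowed. All norms of tensors are Frobenius norms, and $\norm\theta^2=\sum_a\norm{\theta_a}^2$.

\begin{definition}
A \emph{diagram} consists of finitely many factors, each a copy of some $\theta_a$, together with a matching of some of their slots. No two slots of the same factor may be matched. Summing over the matched indices gives a tensor indexed by the unmatched slots, taken in a specified order. The empty diagram has value $1$. A \emph{contraction map} is a tuple of linear combinations of diagrams, where the diagrams and the coefficients do not depend on $d$. A scalar contraction map is a \emph{contraction polynomial}.
\end{definition}

Compositions of contraction maps are contraction maps. We will have a second tuple $u$, which is never subject to any constraint. We call $F(\theta,u)$ \emph{quadratic in $u$} if it is homogeneous of degree two in $u$. A polynomial in $\theta$ alone is covered by multiplying it by $u^2$ for a scalar $u$ and then setting $u=1$. The next lemma is proved in Appendix~\ref{app:toolkit}.

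\begin{lemma}\label{lem:contraction}
\begin{enumerate}
\item[(a)] A diagram $\Gamma$ with factors $T_1,\dots,T_n$ satisfies $\norm\Gamma^2\sos\prod_j\norm{T_j}^2$.
\item[(b)] If $\Gamma$ is scalar and $I\subseteq[n]$, then $\pm\Gamma\sos\frac12\prod_{j\in I}\norm{T_j}^2+\frac12\prod_{j\notin I}\norm{T_j}^2$.
\item[(c)] A contraction polynomial $F$ that is quadratic in $u$ satisfies $\pm F\sos C(1+\norm\theta^2)^c\norm u^2$. On any fixed ball, $|F(\theta,u)-F(\bar\theta,u)|\le L\norm{\theta-\bar\theta}\norm u^2$. The constants do not depend on $d$.
\end{enumerate}
\end{lemma}

Let $\cP_n$ be the space of polynomials of degree at most $n$ on $\R^d$, with the inner product of $L^2(N(0,I_d))$, and let $\Pi_{\le n}$ be the orthogonal projection onto it. We identify $f\in\cP_n$ with its tuple of Hermite tensors $(\E\,\nabla^jf/\sqrt{j!})_{j\le n}$, which has the same norm. An arbitrary tuple is read as a polynomial after symmetrization. Symmetrization, $\Pi_{\le n}$, inner products and, by the Hermite product formula \cite{Jan97}, products of polynomials are all contraction maps.

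\subsection{Certifiable Resilience}

Our first theorem does not involve data.

\begin{theorem}[Dimension-free Positivstellensatz]\label{thm:psatz}
Let $F(\theta,u)$ and finitely many $G_j(\theta)$ be contraction polynomials, with $F$ quadratic in $u$, and let $R,\xi>0$. Suppose that in every dimension $F(\theta,u)\ge0$ whenever $\norm\theta^2\le R+\xi$ and all $G_j(\theta)\ge-\xi$. Then for every $\eps>0$ there is a $D$ such that in every dimension
\[
\{\norm\theta^2\le R,\ G_j(\theta)\ge0\}\vdash_D\ F(\theta,u)+\eps\norm u^2\ge0 .
\]
\end{theorem}

Given points $x_1,\dots,x_N$ and indeterminates $w_1,\dots,w_N$, define the empirical moments $\hat\tau\in\cP_\ell$ by
\[
\ip{\hat\tau,f}=\frac1N\sum_{i=1}^Nw_if(x_i)\qquad\text{for all }f\in\cP_\ell .
\]
The entries of $\hat\tau$ are linear in $w$. The population counterpart, for a measurable $w:\R^d\to[0,1]$, is $\Pi_{\le\ell}w$.

\begin{theorem}[Main theorem]\label{thm:transfer}
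Let $F(\theta,\tau,u)$ and finitely many $G_j(\theta,\tau)$ be contraction polynomials, where $\tau\in\cP_\ell$ and $F$ is quadratic in $u$. Let $R,\xi>0$. Suppose that in every dimension, for every $w:\R^d\to[0,1]$ and $\tau=\Pi_{\le\ell}w$, we have $F(\theta,\tau,u)\ge0$ whenever $\norm\theta^2\le R+\xi$ and all $G_j(\theta,\tau)\ge-\xi$.

Then for every $\eps>0$ there is a $D$ such that for all $d\ge2$ and $N\ge d^D$, with probability at least $1-N^{-1/2}$ over $x_1,\dots,x_N\sim N(0,I_d)$,
\[
\{w_i^2=w_i,\ \norm\theta^2\le R,\ G_j(\theta,\hat\tau)\ge0\}\vdash_D\ F(\theta,\hat\tau,u)+\eps\norm u^2\ge0 .
\]
\end{theorem}

These are proved in Sections~\ref{sec:psatz} and~\ref{sec:sample}. We first draw the consequences.

\begin{corollary}[SoS Carbery--Wright inequality]\label{cor:cw}
Let $\ell\ge1$ and $\eta\in(0,1)$, and put $\delta=(\eta/C\ell)^{2\ell}$ for a suitable absolute constant $C$. There is a $D$ such that for $N\ge d^D$, with probability at least $1-N^{-1/2}$,
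\[
\{w_i^2=w_i\}\vdash_D\ \frac1N\sum_iw_i\,q(x_i)^2\ \ge\ \delta\Big(\frac1N\sum_iw_i-\eta\Big)\norm q^2 ,
\]
where the coefficients of $q\in\cP_\ell$ are unconstrained indeterminates.
\end{corollary}

\begin{proof}
The Carbery--Wright inequality \cite{CW01} states that $\Pr[|q(x)|\le t\norm q]\le C_0\ell\,t^{1/\ell}$ for nonzero $q\in\cP_\ell$. With $C=2C_0$ it gives $\E[wq^2]\ge\delta(\E w-\eta/2)\norm q^2$ for every $w:\R^d\to[0,1]$. Apply Theorem~\ref{thm:transfer} with $\tau\in\cP_{2\ell}$, $u=q$, $\eps=\delta\eta/2$ and $F=\ip{\tau,q^2}-\delta(\ip{\tau,1}-\eta/2)\norm q^2$.
\end{proof}

\begin{definition}\label{def:model}
A \emph{Gaussian model} consists of the following.
\begin{itemize}
\item A parameter $\Theta$, which is a tuple of tensors, and a finite set $\cV$ of constraints $G_j(\Theta)\ge0$. The $G_j$ are contraction polynomials and include $1-\norm\Theta^2$.
\item A data map $X(x,\Theta^*)$ and a cost $\Phi(X,\Theta)$. For each $X$ the cost is an efficiently computable polynomial in $\Theta$ of fixed degree, nonnegative on $\cV$.
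\end{itemize}
We require that $\phi(x)=\Phi(X(x,\Theta^*),\Theta)$ is a polynomial in $x$ given by a contraction map of $(\Theta,\Theta^*)$.

The model is \emph{$(\nu,\delta)$-resilient}, for $\delta>0$, if there is a $\xi>0$ such that in every dimension, for all $\Theta,\Theta^*$ satisfying $\cV$ up to an additive $\xi$ and all $w:\R^d\to[0,1]$,
\[
\E[w\phi]\le\nu+\xi\quad\Longrightarrow\quad\E[w]\cdot\norm{\Theta-\Theta^*}^2\le\delta .
\]
\end{definition}

This is a purely statistical condition. The first conclusion below is certifiable resilience in the sense of \cite{RY20}.

\begin{theorem}[Resilience implies certifiable resilience]\label{thm:resilience}
For every $(\nu,\delta)$-resilient Gaussian model there is a $D$ such that the following holds for $N\ge d^D$ with probability at least $1-N^{-1/2}$. For every $\Theta^*$ satisfying $\cV$, and $X_i=X(x_i,\Theta^*)$,
\[
\Big\{w_i^2=w_i,\ \cV(\Theta),\ \frac1N\sum_iw_i\Phi(X_i,\Theta)\le\nu\Big\}\vdash_D\ \Big(\frac1N\sum_iw_i\Big)\norm{\Theta-\Theta^*}^2\le2\delta .
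\]
If moreover $\sum_{i\in S}\Phi(X_i,\Theta^*)\le\nu N$, then from the corrupted data one can compute in time $N^{O(D)}$ a list of $O(1/\alpha)$ parameters that, with probability at least $0.99$, contains one within distance $2\sqrt\delta/\alpha$ of $\Theta^*$.
\end{theorem}

\subsection{List-decoding}

We use the Frobenius minimization and rounding of \cite{KKK19,RY19,RY20}, applied to several polynomial systems at once. Let $(\cA_c)$ be finitely many systems in the variables $(w,\Theta)$. Each contains $w_i^2=w_i$, the constraint $\sum_iw_i=\alpha N$, and a ball constraint on $\Theta$.

\medskip\noindent\textbf{Algorithm 1.}
\begin{enumerate}
\item Find a probability vector $(\pi_c)$ and pseudoexpectations $\pE_c$ for $\cA_c$ that minimize $\sum_i\beta_i^2$, where $\beta_i=\sum_c\pi_c\pE_c[w_i]$. This is a convex program in the functionals $\pi_c\pE_c$.
\item Sample $(c,i)$ with probability $\pi_c\pE_c[w_i]/(\alpha N)$ and output $\hat\Theta=\pE_c[w_i\Theta]/\pE_c[w_i]$.
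\end{enumerate}

From now on write $s=\frac1N\sum_{i\in S}w_i$ and $Y=\norm{\Theta-\Theta^*}^2$.

\begin{lemma}\label{lem:round}
If $(\mathbf 1_S,\Theta^*)$ satisfies one of the systems, then for every $r>0$,
\[
\Pr\big[\norm{\hat\Theta-\Theta^*}\le r\big]\ge\alpha-\frac1\alpha\sum_c\pi_c\min\Big\{\pE_c[s],\ \frac{\pE_c[sY]}{r^2}\Big\}.
\]
\end{lemma}

\begin{proof}
The feasible vectors $\beta$ form a convex set containing $\mathbf 1_S$. Optimality gives $\ip{\beta,\mathbf 1_S}\ge\norm\beta^2\ge\alpha^2N$, so $i\in S$ with probability at least $\alpha$. By Cauchy--Schwarz for pseudoexpectations, $\norm{\hat\Theta-\Theta^*}^2\le\pE_c[w_iY]/\pE_c[w_i]$. Fix $c$, and consider those $i\in S$ whose output has error above $r$. Their total weight $\frac1N\sum\pE_c[w_i]$ is at most $\pE_c[sY]/r^2$, and trivially at most $\pE_c[s]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:resilience}]
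Apply Theorem~\ref{thm:transfer} with $\theta=(\Theta,\Theta^*)$, $R=2$, $\eps=\delta$ and $F=\delta-\ip{\tau,1}\norm{\Theta-\Theta^*}^2$. The constraints are $\cV(\Theta)$, $\cV(\Theta^*)$ and $\nu-\ip{\tau,\phi}\ge0$. Substituting the true value of $\Theta^*$ gives the certificate.

Run Algorithm 1 on the single system
\[
w_i^2=w_i,\quad\sum_iw_i=\alpha N,\quad\cV(\Theta),\quad w_i\Phi(\tilde X_i,\Theta)\ge0,\quad\sum_iw_i\Phi(\tilde X_i,\Theta)\le\nu N,
\]
which $(\mathbf 1_S,\Theta^*)$ satisfies. This system proves the hypotheses of the certificate for the weights $w_i\mathbf 1[i\in S]$ on the clean data. Hence $\pE[sY]\le2\delta$ at degree $O(D)$. By Lemma~\ref{lem:round} with $r^2=4\delta/\alpha^2$, each output is within $r$ of $\Theta^*$ with probability at least $\alpha/2$. Draw $O(1/\alpha)$ outputs.
\end{proof}

\section{A Dimension-Free Positivstellensatz}\label{sec:psatz}

In this section we prove Theorem~\ref{thm:psatz}. No constant in it depends on $d$. We use the following matrix form of Putinar's theorem.

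\begin{fact}[Scherer and Hol \cite{SH06}]\label{fact:sh}
Let $H(z,u)$ be a polynomial that is quadratic in $u$, and positive whenever $\norm z^2\le K$ and $u\ne0$. Then $H=S_0+(1-\norm z^2/K)S_1$, where $S_0,S_1$ are sums of squares that are quadratic in $u$.
\end{fact}

\subsection{Removing the Constraints}

By Lemma~\ref{lem:contraction}(c) there is an $M>0$ such that $\norm\theta^2\le R$ proves $G_j\le M$ for all $j$. Put
\[
F^*=F+\eps\Big(\big(\norm\theta^2/R\big)^T+\sum_j(1-G_j/M)^{2T}\Big)\norm u^2 .
\]
For large $T$, this contraction polynomial is nonnegative everywhere and in every dimension. To see this, recall that $F\ge-C(1+\norm\theta^2)^c\norm u^2$. If $\norm\theta^2>R+\xi$, the first added term outweighs this bound. If $\norm\theta^2\le R+\xi$ and some $G_j<-\xi$, the corresponding term is at least $\eps(1+\xi/M)^{2T}\norm u^2$ and outweighs it. In the remaining case $F\ge0$.

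The constraints prove that each power in the bracket is at most $1$. For the first this is the geometric series. For the others, put $z=G_j/M$ and use
\[
1-(1-z)^{2T}=\tfrac12\big(z^2(2-z)+z(2-z)^2\big)\sum_{i<T}(1-z)^{2i}.
\]
So the constraints prove $F^*-F\le O(\eps)\norm u^2$. \emph{We may therefore assume that $F\ge0$ everywhere and that the only constraint is $\norm\theta^2\le R$.}

\subsection{Projecting to Constant Dimension}

Let $m$ be at least the order of every tensor in $\theta$ and $u$. Let $g_1,\dots,g_m\sim N(0,I_d/m)$ be independent. These are real random vectors, not indeterminates. For a tensor $T$ of order $k$ over $\R^d$, define a tensor $T'$ over $\R^m$ by
\[
T'_{b_1\dots b_k}=\begin{cases}\ip{T,\,g_{b_1}\otimes\dots\otimes g_{b_k}}&\text{if }b_1,\dots,b_k\text{ are distinct},\\0&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:sketch}
We have $\pm\big(\E\,F(\theta',u')-F(\theta,u)\big)\sos\frac Cm(1+\norm\theta^2)^c\norm u^2$, where $C$ and $c$ depend only on $F$.
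\end{lemma}

\begin{proof}
Let $\Gamma$ be a diagram of $F$ with $e$ matched pairs. Then $\Gamma(\theta',u')$ is a sum over colourings of the pairs by $[m]$ in which the slots of each factor get distinct colours. A slot of colour $b$ is filled with $g_b$.

By Wick's formula, the expectation of one term is $m^{-e}$ times a sum over the perfect matchings of the slots that respect colours. Each such matching is a diagram in $(\theta,u)$ with the same factors as $\Gamma$, because it cannot join two slots of one factor. An injective colouring contributes exactly $m^{-e}\Gamma(\theta,u)$. At most $e^2m^{e-1}$ colourings are not injective, and each contributes at most $(2e-1)!!$ diagrams. So $\E\,\Gamma(\theta',u')-\Gamma(\theta,u)$ is a combination of boundedly many diagrams with coefficients $O(1/m)$. Apply Lemma~\ref{lem:contraction}(c).
\end{proof}

We now reveal $g_1,\dots,g_m$ in order. Write $\E_t$ for the expectation over $g_t$ alone, and let
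\[
F_t=\E\big[F(\theta',u')\mid g_1,\dots,g_t\big].
\]
A \emph{partial evaluation at time $t$} of a tensor is obtained by filling some of its slots, possibly none, with distinct vectors from $g_1,\dots,g_t$. Let $R_t$ be the sum of the squared norms of all partial evaluations at time $t$ of the tensors in $\theta$. Define $U_t$ in the same way from $u$. For fixed $g_1,\dots,g_t$ these are sums of squares of linear forms, and
\begin{equation}\label{eq:ends}
R_0=\norm\theta^2,\qquad U_0=\norm u^2,\qquad\norm{\theta'}^2\sos R_m,\qquad\norm{u'}^2\sos U_m .
\end{equation}

\begin{lemma}\label{lem:moment}
For all $n\ge0$ and $1\le t\le m$, \ $\E_t[R_t^nU_t]\sos2\cdot6^n\,n!\;R_{t-1}^nU_{t-1}$.
\end{lemma}

\begin{proof}
A partial evaluation that uses $g_t$ arises from a unique one at time $t-1$ by filling one open slot. Hence, with $g=\sqrt m\,g_t\sim N(0,I_d)$,
\[
R_t=R_{t-1}+\norm{Ag}^2,\qquad U_t=U_{t-1}+\norm{Bg}^2,
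\]
where the matrices $A$ and $B$ do not depend on $g_t$ and are linear in $\theta$ and $u$ respectively. Each tensor has at most $m$ open slots, so $\norm A^2\sos R_{t-1}$ and $\norm B^2\sos U_{t-1}$.

By Wick's formula, $\E\,\norm{Ag}^{2j}\norm{Bg}^2$ is a sum of $(2j+1)!!$ scalar diagrams, each with $2j$ copies of $A$ and two copies of $B$. Split the factors evenly and apply Lemma~\ref{lem:contraction}(b). This gives
\[
\E\,\norm{Ag}^{2j}\norm{Bg}^2\sos(2j+1)!!\,R_{t-1}^jU_{t-1}.
\]
In the same way $\E\,\norm{Ag}^{2j}\sos(2j+1)!!\,R_{t-1}^j$. Expand $R_t^n$ by the binomial theorem and use $(2n+1)!!\le3^nn!$.
\end{proof}

Lemma~\ref{lem:contraction}(c) and \eqref{eq:ends} give $\pm F_m\sos C(1+R_m)^cU_m$. By applying Lemma~\ref{lem:moment} repeatedly we obtain a polynomial $h(r)=C'(1+r)^c$, depending only on $F$ and $m$, such that
\begin{equation}\label{eq:crude}
\pm F_t\sos h(R_t)\,U_t\qquad(0\le t\le m).
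\end{equation}

\subsection{Averaging One Vector at a Time}

\begin{lemma}\label{lem:induction}
For all $0\le t\le m$, $\eps\in(0,1)$ and $K>0$ there is an integer $n\ge1$, independent of $d$ and of $g_1,\dots,g_t$, such that
\[
0\sos F_t+\big(\eps+(R_t/K)^n\big)U_t .
\]
\end{lemma}

\begin{proof}
We use downward induction on $t$.

\emph{The case $t=m$.} Regard $F(z,v)$ as a polynomial in tensors $z,v$ over $\R^m$, and put $y=\norm z^2/K$. Since $F\ge0$, Fact~\ref{fact:sh} gives
\[
F+\tfrac\eps2\norm v^2=S_0+(1-y)S_1 .
\]
Bounding $S_1$ monomial by monomial gives $S_1\sos C_1(1+y)^{c_1}\norm v^2$ for some $C_1,c_1$. For every integer $j\ge1$ we have $1-y+y^j/j\ge0$ on $[0,\infty)$. Therefore
\[
F+\Big(\frac\eps2+\frac{C_1}{j}y^j(1+y)^{c_1}\Big)\norm v^2=S_0+\Big(1-y+\frac{y^j}j\Big)S_1+\frac{y^j}j\Big(C_1(1+y)^{c_1}\norm v^2-S_1\Big)
\]
is a sum of squares. For large $j$ the bracket on the left is at most $\eps+y^{j+c_1}$ on $[0,\infty)$. Substitute $z=\theta'$ and $v=u'$, and use \eqref{eq:ends}.

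\emph{From $t$ to $t-1$.} Let $\eps'$ and $K'$ be the parameters wanted at time $t-1$. Put $\zeta=\eps'/4$ and $\lambda=1/(12K')$. Choose $\eps\in(0,1)$, and then $K_0>0$, so that
\begin{equation}\label{eq:choice}
\eps\,(2+h(r))\le\tfrac\zeta8e^{\lambda r}\quad\text{for }r\ge0,\qquad\qquad\frac{h(r)}{4\eps}\le\tfrac\zeta8e^{\lambda r}\quad\text{for }r\ge K_0 .
\end{equation}
Let $K=2K_0/\eps$, and let $n$ be given by the induction hypothesis for $\eps$ and $K$. For a function $p$ on $[0,\infty)$ define
\[
E_p(r)=p(r)^2\big(\eps+(r/K)^n\big)+\Big(\eps+\frac{(1-p(r)^2)^2}{4\eps}\Big)h(r).
\]

We claim that for every polynomial $p$,
\begin{equation}\label{eq:cutoff}
0\sos F_t+E_p(R_t)\,U_t .
\end{equation}
Write $\psi=1-p(R_t)^2$, $a=\eps+\psi^2/(4\eps)$ and $H=h(R_t)U_t$. The right side of \eqref{eq:cutoff} equals
\[
p(R_t)^2\Big(F_t+\big(\eps+(R_t/K)^n\big)U_t\Big)+\frac{a+\psi}2(H+F_t)+\frac{a-\psi}2(H-F_t).
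\]
The first term is a sum of squares by induction. The other two are sums of squares by \eqref{eq:crude}, since $a\pm\psi=(2\eps\pm\psi)^2/(4\eps)$. This proves the claim.

Next we choose $p$. Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,K_0]$ and equal to $0$ on $[2K_0,\infty)$. Then $\chi(r)^2(r/K)^n\le\eps$, so \eqref{eq:choice} gives $E_\chi(r)\le\frac\zeta4e^{\lambda r}$.

For $\mu>0$ the functions $r^je^{-\mu r}$ span a dense subspace of $C_0[0,\infty)$. Indeed, a finite signed measure that annihilates them has a Laplace transform that vanishes to infinite order at $\mu$, so the measure is zero. Hence for any $\omega\in(0,1)$ there is a polynomial $p$ with $|p(r)-\chi(r)|\le\omega e^{\lambda r/8}$ on $[0,\infty)$. Then $|E_p(r)-E_\chi(r)|$ is at most $\omega e^{\lambda r/2}$ times a polynomial that does not depend on $p$ or $\omega$. For small $\omega$ we get $E_p(r)\le\frac\zeta2e^{\lambda r}$.

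The Taylor sums of $e^{\lambda r}$ increase, converge uniformly on compact sets, and eventually have larger degree than $E_p$. So for some $n'\ge1$,
\[
E_p(r)\le\zeta\sum_{j\le n'}\frac{(\lambda r)^j}{j!}\qquad\text{for all }r\ge0 .
\]
Insert this in \eqref{eq:cutoff} and average over $g_t$. By Lemma~\ref{lem:moment} and the inequality $y^j\le1+y^{n'}$ for $y\ge0$,
\[
-F_{t-1}\sos2\zeta\sum_{j\le n'}2^{-j}\Big(\frac{R_{t-1}}{K'}\Big)^jU_{t-1}\sos\Big(\eps'+\Big(\frac{R_{t-1}}{K'}\Big)^{n'}\Big)U_{t-1}.
\]
None of the choices depended on $d$ or on the vectors $g_b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:psatz}]
Assume $\eps<1$. Choose $m$ so that $C(1+R)^c/m\le\eps$ in Lemma~\ref{lem:sketch}. Combine that lemma with Lemma~\ref{lem:induction} for $t=0$ and $K=R/\eps$. We obtain $0\sos F+\pi(\norm\theta^2)\norm u^2$, where
\[
\pi(r)=\eps+(\eps r/R)^n+\tfrac Cm(1+r)^c .
\]
This polynomial has nonnegative coefficients, and $\pi(R)\le3\eps$. So $\pi(R)-\pi(r)$ is $R-r$ times a polynomial with nonnegative coefficients. Hence $\norm\theta^2\le R$ proves $F+3\eps\norm u^2\ge0$, in a degree that does not depend on $d$. Rescale $\eps$.
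\end{proof}

\section{From Gaussian Space to the Sample}\label{sec:sample}

Let $\cK=\{\Pi_{\le\ell}w\mid w:\R^d\to[0,1]\}$ be the set of true moments. It is a compact convex subset of the unit ball of $\cP_\ell$, and its support function is $v\mapsto\E\,v_+$, where $v_+=\max(v,0)$. To use Theorem~\ref{thm:psatz} we need SoS to see that $\hat\tau$ is close to $\cK$. We do this by computing a separating hyperplane, and a bound on its support function, with contraction maps.

The following lemma lets contraction maps imitate nonlinear functions. Its proof is in Appendix~\ref{app:omitted}.

\begin{lemma}\label{lem:approx}
Let $\varphi:\R\to\R$ be continuous with $|\varphi(y)|\le C(1+|y|)$, and let $\ell,B\ge1$ and $\omega>0$. There are an $n$ and a contraction map $\Psi:\cP_\ell\to\cP_n$ such that in every dimension
\[
\norm{q\cdot(\Psi(f)-\varphi\circ f)}_{L^2}\le\omega\qquad\text{for all }f,q\in\cP_\ell\text{ with }\norm f,\norm q\le B .
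\]
\end{lemma}

Call the sample \emph{$(n,\delta)$-regular} if $\frac1N\sum_if(x_i)^2\le(1+\delta)\norm f^2$ for all $f\in\cP_n$.

\begin{lemma}\label{lem:witness}
For every $\delta\in(0,1)$ there are a contraction polynomial $W(\tau)$ and integers $n\ge\ell$ and $D$ such that in every dimension:
\begin{enumerate}
\item[(a)] $W(\tau)\ge\frac12\dist(\tau,\cK)^2-12\delta$ for all $\tau\in\cP_\ell$ with $\norm\tau\le2$;
\item[(b)] on every $(n,\delta)$-regular sample, $\{w_i^2=w_i\}\vdash_DW(\hat\tau)\le0$ and $\{w_i^2=w_i\}\vdash_D\norm{\hat\tau}^2\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The hyperplane.} Let $\psi(y)=\frac12(y+\sqrt{y^2+\delta^2})$. Then $y_+\le\psi(y)\le y_++\delta/2$, $0\le\psi'\le1$ and $0\le\psi''\le1/(2\delta)$. For $\norm\tau\le2$ define on $\cP_\ell$
\[
J(v)=\ip{v,\tau}-\E\,\psi(v)-\tfrac12\norm v^2,\qquad\text{so that}\qquad\nabla J(v)=\tau-\Pi_{\le\ell}\,\psi'(v)-v .
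\]
Let $\bar\tau$ be the point of $\cK$ nearest to $\tau$. For $v=\tau-\bar\tau$ we have $\E\,v_+=\ip{v,\bar\tau}$. Hence $\max J\ge\frac12\dist(\tau,\cK)^2-\delta/2$.

The function $J$ is $1$-strongly concave, so its maximizer $v^*$ satisfies $\norm{v^*}\le\norm{\nabla J(0)}\le3$. With $\beta=(1+1/(2\delta))^{-1}$, the map $v\mapsto v+\beta\nabla J(v)$ is $(1-\beta)$-Lipschitz and fixes $v^*$. By Lemma~\ref{lem:approx}, a contraction map of $(v,\tau)$ approximates it on $\norm v\le7$ within any given $\omega\le\beta$. Iterate that map from $v=0$. The $t$-th iterate is within $3(1-\beta)^t+\omega/\beta$ of $v^*$, so it stays in this ball, on which $J$ is $10$-Lipschitz.

Taking $t$ large and $\omega$ small, both depending only on $\delta$, we obtain a contraction map $v=v(\tau)$ with $\norm v\le7$ and $J(v)\ge\max J-\delta$. In particular
\begin{equation}\label{eq:separate}
\ip{v,\tau}-\E\,v_+\ge\tfrac12\dist(\tau,\cK)^2-\tfrac32\delta .
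\end{equation}

\emph{The support function.} Put $a_0=(v^2+\delta^2)^{1/4}$ and $b_0=v/a_0$. Pointwise,
\[
a_0b_0=v,\qquad|b_0|\le|v|/\sqrt\delta,\qquad\tfrac14(a_0+b_0)^2\le v_++\delta/4 .
\]
Let $\omega\in(0,1)$. Lemma~\ref{lem:approx} gives a contraction map $a=a(\tau)$ with $\norm{a-a_0}\le\omega$ and $\norm{v(a-a_0)}\le\omega$. Note that $\norm a\le4$. Apply the lemma again, with the degree of $a$ in place of $\ell$. This gives a contraction map $b=b(\tau)$ with $\norm{b-b_0}\le\omega$ and $\norm{a(b-b_0)}\le\omega$. Since $v-ab=(a_0-a)b_0+a(b_0-b)$, for small $\omega$ we have
\begin{equation}\label{eq:factor}
\norm{v-ab}\le\delta,\qquad\tfrac14\norm{a+b}^2\le\E\,v_++\delta .
\end{equation}

\emph{The polynomial $W$.} Define
\[
W(\tau)=\ip{v,\tau}-(1+\delta)\Big(\frac{\norm{a+b}^2}4+\frac{\norm{v-ab}^2}{2\delta}\Big)-\frac\delta2 .
\]
By \eqref{eq:factor} the bracket is at most $\E\,v_++\frac32\delta$, which is at most $\frac{17}2$. So $W\ge\ip{v,\tau}-\E\,v_+-\frac{21}2\delta$, and \eqref{eq:separate} gives (a).

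For (b), let $n$ bound the degrees in $x$ of $v$, $a$, $b$ and $ab$. For scalar indeterminates with $w^2=w$ we have the identity
\[
\frac{(a+b)^2}4+\frac{(v-ab)^2}{2\delta}+\frac\delta2-wv=(1-w)^2\Big(\frac{(a+b)^2}4+\frac\delta2\Big)+\frac{w^2(a-b)^2}4+\frac{(v-ab-\delta w)^2}{2\delta}.
\]
Use it with $w_i$ and the values at $x_i$ of $v(\hat\tau)$, $a(\hat\tau)$ and $b(\hat\tau)$, and average over $i$. The average of $w_iv(x_i)$ is $\ip{v,\hat\tau}$. Regularity is an inequality between quadratic forms, so it has an SoS proof, and we apply it to $a+b$ and to $v-ab$. The result is $W(\hat\tau)\le0$.

Finally, the map $f\mapsto(f(x_i)/\sqrt N)_i$ on $\cP_\ell$ has operator norm at most $\sqrt2$, and $\hat\tau$ is its adjoint applied to $w/\sqrt N$. So $\norm{\hat\tau}^2\sos\frac2N\sum_iw_i^2$, and $w_i^2=w_i$ proves that this is at most $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
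Let $\delta\le\min(\xi,1)/2$ be small, and take $W$ and $n$ from Lemma~\ref{lem:witness}. Suppose that $(\theta,\tau)$ satisfies the constraints
\begin{equation}\label{eq:axioms}
\norm\theta^2\le R,\qquad\norm\tau^2\le2,\qquad W(\tau)\le0,\qquad G_j(\theta,\tau)\ge0
\end{equation}
up to an additive $\delta$. By Lemma~\ref{lem:witness}(a), $\tau$ is within $\sqrt{26\delta}$ of some $\bar\tau\in\cK$. For small enough $\delta$, Lemma~\ref{lem:contraction}(c) gives $G_j(\theta,\bar\tau)\ge-\xi$ and
\[
F(\theta,\tau,u)\ge F(\theta,\bar\tau,u)-\tfrac\eps2\norm u^2\ge-\tfrac\eps2\norm u^2 .
\]
So Theorem~\ref{thm:psatz} applies to $F+\frac\eps2\norm u^2$, with the constraints \eqref{eq:axioms} and the ball $\norm\theta^2+\norm\tau^2\le R+2$. It proves $F+\eps\norm u^2\ge0$ in a degree independent of $d$. Substitute $\tau=\hat\tau$. On an $(n,\delta)$-regular sample, Lemma~\ref{lem:witness}(b) supplies the constraints on $\norm\tau^2$ and $W$.

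It remains to bound the probability of regularity. Take an orthonormal basis of $\cP_n$, which has at most $(d+1)^n$ elements. By hypercontractivity, each entry of its empirical Gram matrix has variance at most $9^n/N$. By Markov's inequality, that matrix is within $\delta$ of the identity in Frobenius norm except with probability $9^n(d+1)^{2n}/(\delta^2N)$. This is at most $N^{-1/2}$ when $N\ge d^D$ and $D$ is large.
\end{proof}

\section{Subspace Recovery and Polynomial Regression}

Theorem~\ref{thm:resilience} needs bounded parameters and reaches a fixed accuracy. For least squares costs, Corollary~\ref{cor:cw} removes both restrictions, because it places no bound on $q$.

Let $\Theta$ be a vector of parameters, and let $\cV$ be a system of constraints of degree at most $2\ell$ satisfied by $\Theta^*$. The algorithm is given $\cV$ and, for each data point, a vector $Q_i(\Theta)$ of polynomials of degree at most $\ell$, called its residual. The total size of this input is $N^{O(1)}$. Let $q(x,\Theta)$ be an unknown vector of polynomials of degree at most $\ell$ in each of $x$ and $\Theta$. Assume that $\cV$ proves, in degree $4\ell$,
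\begin{equation}\label{eq:ls}
\norm{\Theta-\Theta^*}^2\le\E_x\norm{q(x,\Theta)}^2\le\kappa\norm{\Theta-\Theta^*}^2,\qquad\sum_{i\in S}\norm{Q_i(\Theta)-q(x_i,\Theta)}^2\le\sigma^2N .
\end{equation}

\begin{theorem}\label{thm:ls}
There is a $D=D(\alpha,\ell,\kappa)$ such that the following holds for $N\ge d^D$. Given $\sigma$, $\eps$ and a bound $\rho_0\ge\norm{\Theta^*}$, one can compute in time $N^{O(D)}\polylog(\rho_0/\eps)$ a list of $O(1/\alpha)$ vectors that, with probability at least $0.9$, contains one within distance $\eps+(C\ell\kappa/\alpha^2)^\ell\sigma/\alpha$ of $\Theta^*$.
\end{theorem}

\begin{proof}
Let $\eta=\alpha^2/(160\kappa)$, take $\delta$ from Corollary~\ref{cor:cw}, and assume that its certificate exists. The algorithm keeps a list of centres, one of which is within a radius $\rho$ of $\Theta^*$. It starts with the centre $0$ and $\rho=\rho_0$. While $\rho>\max\{\eps,\,8\sigma/(\alpha\sqrt\delta)\}$, it runs Algorithm 1 with one system for each centre $c$:
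\[
\cA_c=\Big\{w_i^2=w_i,\quad\sum_iw_i=\alpha N,\quad\cV(\Theta),\quad\sum_iw_i\norm{Q_i(\Theta)}^2\le\sigma^2N,\quad\norm{\Theta-c}^2\le\rho^2\Big\}.
\]
It then replaces the list by independent outputs of Algorithm 1 and halves $\rho$. We show that each output is within $\rho/2$ of $\Theta^*$ with probability at least $\alpha/2$.

By \eqref{eq:ls}, $q(\cdot,\Theta^*)=0$, so $(\mathbf 1_S,\Theta^*)$ satisfies $\cA_c$ for the good centre. Every $\cA_c$ proves
\[
\frac1N\sum_{i\in S}w_i\norm{q(x_i,\Theta)}^2\le\frac2N\sum_{i\in S}w_i\norm{Q_i}^2+\frac2N\sum_{i\in S}\norm{Q_i-q(x_i,\Theta)}^2\le4\sigma^2 .
\]
Apply Corollary~\ref{cor:cw} to each coordinate of $q(\cdot,\Theta)$, with the weights $w_i\mathbf 1[i\in S]$, and add. This proves $\delta(s-\eta)\E_x\norm q^2\le4\sigma^2$. Let $\Delta=\norm{c-\Theta^*}$. The system $\cA_c$ also proves $\Delta^2/2-\rho^2\le Y\le2\Delta^2+2\rho^2$. Together with \eqref{eq:ls} we get
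\[
\pE_c[sY]\le\eta\kappa\,(2\Delta^2+2\rho^2)+4\sigma^2/\delta .
\]
If $\Delta\le2\rho$, then
\[
\frac{\pE_c[sY]}{(\rho/2)^2}\le40\eta\kappa+\frac{16\sigma^2}{\delta\rho^2}\le\frac{\alpha^2}2 .
\]
If $\Delta>2\rho$, then $\cA_c$ proves $Y\ge\Delta^2/4$, and so
\[
\pE_c[s]\le\frac{4\,\pE_c[sY]}{\Delta^2}\le10\eta\kappa+\frac{4\sigma^2}{\delta\rho^2}\le\frac{\alpha^2}2 .
\]
Lemma~\ref{lem:round} with $r=\rho/2$ now gives success probability at least $\alpha/2$.

There are $T=O(\log(2+\rho_0/\eps))$ rounds. Draw $O(\alpha^{-1}\log(2T))$ outputs in each round but the last, and $O(1/\alpha)$ in the last. All rounds succeed with probability at least $0.95$. The final radius is at most $\max\{\eps,8\sigma/(\alpha\sqrt\delta)\}$, and $\delta^{-1/2}=(O(\ell\kappa)/\alpha^2)^\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subspace}]
Let $\Theta=\Pi$ be a symmetric matrix, $\Theta^*=P$, and $\cV=\{\Pi^2=\Pi,\ \Tr\Pi=k\}$. Put $Q_i=\sqrt2\,(I-\Pi)\tilde X_i$ and $q=\sqrt2\,(I-\Pi)G(x)$. Modulo $\cV$,
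\[
2\norm{(I-\Pi)P}_F^2=2k-2\Tr(\Pi P)=\norm{\Pi-P}_F^2,\qquad\norm{\gamma_i}^2-\norm{(I-\Pi)\gamma_i}^2=\norm{\Pi\gamma_i}^2 .
\]
Since $P\preceq\E\,GG^T\preceq\kappa P$, the conditions \eqref{eq:ls} hold with $2\sigma^2$ in place of $\sigma^2$. Apply Theorem~\ref{thm:ls} with $\rho_0=\sqrt k$ and accuracy $\eps/2$. Replace each output by the nearest rank $k$ projection, which is the projection onto its top $k$ eigenvectors. This at most doubles the error.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regression}]
Let $\Theta$ be the Hermite tensors of $p\in\cP_\ell$, with no constraints. For a data point $(\tilde x_i,\tilde y_i)$ put $Q_i=p(\tilde x_i)-\tilde y_i$, and let $q=p-p^*$. Then \eqref{eq:ls} holds with $\kappa=1$, and Theorem~\ref{thm:ls} applies.
\end{proof}

\section{Hardness of Univariate Certificates}\label{sec:hard}

The certificates of \cite{KKK19,RY19,RY20,BK21} use a nonnegative univariate polynomial $I$ with $I(0)\ge1$ whose expectation at $\ip{v,X}$ is small. For inliers with a coordinate equal to $x_1^3$, no such polynomial exists in any degree. The proof is Krein's classical argument from the moment problem.

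\begin{lemma}
There is a $c>0$ such that $\E_{g\sim N(0,1)}I(g^3)\ge c$ for every polynomial $I$ that is nonnegative on $\R$ and has $I(0)\ge1$.
\end{lemma}

\begin{proof}
Write $I=|h|^2$ on $\R$, where every root $z$ of $h$ has $\operatorname{Im}z\le0$. Let $p(t)=1/(\pi(1+t^2))$. The Poisson formula gives $\int\log|t-z|\,p(t)\,dt=\log|i-z|$, and $|i-z|\ge|z|$. Hence $\int p\log I\ge\log I(0)\ge0$.

The density of $g^3$ is $f(t)=|t|^{-2/3}e^{-|t|^{2/3}/2}/(3\sqrt{2\pi})$. By Jensen's inequality,
\[
\log\E\,I(g^3)=\log\int\frac{If}p\,p\ \ge\ \int p\log I+\int p\log\frac fp\ \ge\ \int p\log\frac fp .
\]
The last integral is finite and does not depend on $I$.
\end{proof}

Corollary~\ref{cor:cw} escapes this obstruction because its certificate is not a function of the value $q(x)$ alone.

\appendix

\section{Sum-of-Squares Toolkit}\label{app:toolkit}

\begin{proof}[Proof of Lemma~\ref{lem:contraction}]
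Parts (a) and (b) allow the slots to have different dimensions.

(a) Add the factors one at a time. No factor is matched with itself, so after reshaping each step is a matrix product $AB$, where $A$ is the diagram so far and $B$ is the new factor. Let $a_i$ be the rows of $A$ and $b_j$ the columns of $B$. Then
\[
\norm A^2\norm B^2-\norm{AB}^2=\sum_{i,j}\big(\norm{a_i}^2\norm{b_j}^2-\ip{a_i,b_j}^2\big),
\]
which is a sum of squares by Lagrange's identity. Induction gives the claim.

(b) Write $\Gamma=\ip{\Gamma_1,\Gamma_2}$, where $\Gamma_1$ and $\Gamma_2$ are the diagrams formed by the two groups of factors. Use $\pm2\ip{\Gamma_1,\Gamma_2}\sos\norm{\Gamma_1}^2+\norm{\Gamma_2}^2$ and (a).

(c) Apply (b) to each diagram of $F$, with one factor from $u$ in each group. For the Lipschitz bound, change the factors from $\theta$ to $\bar\theta$ one at a time and use (a).
\end{proof}

\section{Omitted Proofs}\label{app:omitted}

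\begin{proof}[Proof of Lemma~\ref{lem:approx}]
We use Gaussian hypercontractivity \cite{Jan97}: a polynomial $f$ of degree at most $\ell$ with values in a Hilbert space satisfies $\norm f_{L^p}\le(p-1)^{\ell/2}\norm f$ for $p\ge2$. No constant below depends on $d$.

\emph{Reduction to exponentials.} Given $T$, take a continuous periodic function that equals $\varphi$ on $[-T,T]$ and is bounded by $C(1+T)$. Approximate it uniformly within $1/T$ by a trigonometric polynomial $\varphi_T$. Then
\[
|\varphi(y)-\varphi_T(y)|\le1/T+2C(1+|y|)\,\mathbf 1[|y|>T].
\]
By H\"older's inequality and hypercontractivity, $\norm{q\cdot(\varphi\circ f-\varphi_T\circ f)}$ tends to $0$ as $T\to\infty$, uniformly in $f$ and $q$. After rescaling $f$, enlarging $B$ and taking real and imaginary parts, it suffices to treat $\varphi(y)=e^{iy}$.

\emph{Multiplication.} Let $g$ lie in the Hermite space of degree $j\ge1$, and let $q\in\cP_\ell$. Then
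\begin{equation}\label{eq:mult}
\norm{qg}\le\norm q_{L^{2j+2}}\norm g_{L^{2+2/j}}\le e\,(2j+1)^{\ell/2}\norm q\norm g .
\end{equation}
The final bound also holds for $j=0$. So if $\norm q\le B$, multiplication by $q$ has norm $O(n^{(\ell+1)/2})$ on $\cP_n$.

\emph{Hermite tails.} Fix $p$. By the chain rule, $\nabla^pe^{if}$ is $e^{if}$ times a fixed linear combination of tensor products of derivatives of $f$. Since $\E\norm{\nabla^jf}^2\le\ell^j\norm f^2$, H\"older's inequality and hypercontractivity bound $\E\norm{\nabla^pe^{if}}^2$ in terms of $p$, $\ell$ and $B$. If $g_j$ is the degree $j$ Hermite component of $e^{if}$, then
\[
\E\norm{\nabla^pe^{if}}^2=\sum_jj(j-1)\cdots(j-p+1)\norm{g_j}^2 .
\]
Hence $\norm{g_j}=O_p(j^{-p/2})$ for every $p$. Summing \eqref{eq:mult} over $j>n$, we see that
\[
\xi_n=\sup\big\{\norm{q\,(e^{if}-\Pi_{\le n}e^{if})}\ :\ d\ge1,\ f,q\in\cP_\ell,\ \norm f,\norm q\le B\big\}
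\]
decays faster than every power of $n$.

\emph{The contraction map.} Let $M$ be the self-adjoint operator $g\mapsto\Pi_{\le n}(fg)$ on $\cP_n$. Put $y(t)=\Pi_{\le n}e^{itf}$ for $t\in[0,1]$. Then $y(0)=1$ and
\[
y'(t)=iMy(t)+i\,\Pi_{\le n}\big(f\,(e^{itf}-\Pi_{\le n}e^{itf})\big).
\]
The last term has norm at most $\xi_n$, and $e^{itM}$ is unitary. Duhamel's formula gives $\norm{y(1)-e^{iM}1}\le\xi_n$.

The norm of $M$ is bounded in terms of $n$, $\ell$ and $B$. So for some $J$ independent of $d$ and $f$, the sum
\[
\Psi(f)=\sum_{j\le J}\frac{(iM)^j1}{j!}
\]
is within $2^{-n}$ of $e^{iM}1$. Each $M^j1$ is obtained from $f$ by products and projections, so the real and imaginary parts of $\Psi$ are contraction maps. Finally,
\[
\norm{q\,(\Psi(f)-e^{if})}\le O\big(n^{(\ell+1)/2}\big)\,(2^{-n}+\xi_n)+\xi_n ,
\]
which is at most $\omega$ for large $n$.
\end{proof}

\end{document}
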